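\documentclass[12pt]{amsart}
\usepackage{amssymb,a4wide}
\renewcommand{\thesubsection}{\thesection(\roman{subsection})}
\numberwithin{equation}{section}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Corollary}[equation]{Corollary}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{Remark}[equation]{Remark}
\newtheorem*{Claim}{Claim}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\c}{}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\fA}{\mathfrak A}
\newcommand{\fM}{\mathfrak M}
\newcommand{\ft}{\mathfrak t}
\newcommand{\bM}{\mathbf M}
\newcommand{\be}{\mathbf e}
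\newcommand{\vt}{\vartheta}
\newcommand{\St}{\operatorname{St}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\hgt}{\operatorname{ht}}

\begin{document}

\title[Mirror symmetry for slices and quiver varieties]{Three-dimensional mirror symmetry for the geometric Satake correspondence -- affine Grassmannian slices and quiver varieties of type $ADE$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Higgs branch of a framed quiver gauge theory of type $ADE$ is a quiver variety, and its Coulomb branch is a slice in the affine Grassmannian. We prove the conjecture of Aganagic and Okounkov on elliptic stable envelopes for this pair, whenever the slice has a symplectic resolution. After equivariant and K\"ahler parameters are exchanged, the stable envelopes of the two varieties are transposes of each other, and are restrictions of a single class on the product. This was known in type $A$ and for abelian gauge groups. The proof identifies a change of the stability parameter across a wall with hyperbolic restriction to a Levi subgroup of semisimple rank one.
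\end{abstract}

\maketitle

\section*{Introduction}

Let $Q$ be a quiver of type $ADE$, and $G$ the corresponding adjoint group. A sequence $\lambda_1,\dots,\lambda_\ell$ of fundamental weights and a dominant weight $\mu$ define a framed quiver gauge theory, hence two varieties. The Higgs branch is a quiver variety $X$. The Coulomb branch is a slice in the affine Grassmannian of $G$ \cite{BFN1}, partially resolved by a convolution diagram $Y$ \cite{BFN2}. A torus acts on each, and in both cases the top homology of the attracting set is the $\mu$-weight space of $V(\lambda_1)\otimes\dots\otimes V(\lambda_\ell)$. For $X$ this is \cite{Na-tensor}, and for $Y$ it is the geometric Satake correspondence \cite{MV}. This parallel guides the Kac-Moody version of the correspondence in \cite{BFN1,Na-Satake}, but the two constructions are carried out separately there.

Aganagic and Okounkov proposed a direct relation between the two attracting sets \cite[\S1.3]{AO}. Attracting manifolds have canonical extensions to classes in equivariant elliptic cohomology, called stable envelopes. They depend on equivariant parameters and on K\"ahler parameters. The conjecture says that the stable envelopes of $X$ and of $Y$ are the same functions, with the two kinds of parameters exchanged. It is one of the basic mathematical formulations of three-dimensional mirror symmetry.

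The conjecture was proved for cotangent bundles of Grassmannians and of full flag varieties by Rim\'anyi, Smirnov, Varchenko and Zhou \cite{RSVZ1,RSVZ2}, for abelian gauge groups by Smirnov and Zhou \cite{SZ}, and for all bow varieties of finite type $A$ by Botta and Rim\'anyi \cite{BR}. Rim\'anyi and Weber treated Langlands dual flag varieties \cite{RW}. In type $A$, both branches are bow varieties \cite{NT}, and have descriptions by linear algebra. No such description of $Y$ is available in types $D$ and $E$ in general, nor does $Y$ come with a polarization, which is the usual starting point for stable envelopes.

In this paper we prove the conjecture for every $ADE$ slice which has a symplectic resolution (Theorem~\ref{thm:main} and Corollary~\ref{cor:interface}). These are exactly the cases in which the torus has isolated fixed points in $X$. They include all tensor products of minuscule representations. We construct the stable envelopes of $Y$ along the way.

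The strategy is a reduction to type $A_1$, as in \cite{Na-Satake}, where a Chevalley generator is obtained from a one parameter subgroup on a wall of the Weyl chamber. A chamber has two meanings for us: it is a stability parameter for $X$, and a choice of attracting directions for $Y$. We cross the wall of a root $\beta$ on both sides. On $Y$, the stable envelopes change by a matrix computed from the fixed point set $Y^{\ker\beta}$, a union of slices of type $A_1$. On $X$, the variety itself changes. We extend the stable envelope over the locus which is semistable on the wall, and find that it changes by a matrix computed from cotangent bundles of Grassmannians. The two matrices agree. The product of these matrices over all positive roots has a unique factorization into triangular matrices, and the factors are the stable envelopes. In this way we never need a formula for either side.

Several ingredients have earlier sources. The factorization of $R$-matrices over walls is due to Maulik and Okounkov \cite{MO}. The comparison of two recursions over the Weyl group is the method of \cite{RW}. Danilenko studied stable envelopes of slices in ordinary cohomology by reduction to $A_1$ \cite{Da}. Our wall-crossing matrix is an elliptic form of the dynamical Weyl group \cite{EV}, whose rational form was found on the affine Grassmannian in \cite{BF,GR}. The extension of a class by means of an auxiliary framing is taken from \cite{AO2}; see also \cite{Ok2}.

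We do not consider affine quivers, which have an imaginary wall. We also say nothing on mirror symmetry of vertex functions, known in finite type $A$ \cite{BD}, as we have no theory of quasimaps to $Y$.

The paper is organized as follows. In \S\ref{sec:statement} we state the result. In \S\ref{sec:weights} we collect facts on weights and define the signs in the statement. Type $A_1$ is treated in \S\ref{sec:A1}. In \S\ref{sec:torus} we construct stable envelopes of $Y$ and study how they cross a wall. The same question for $X$ is answered in \S\ref{sec:stability}, which is the main step. The proof is completed in \S\ref{sec:proof}.

\subsection*{Notation}

Fix $\tau$ in the upper half plane and put $\be(x)=e^{2\pi ix}$. Let $\vt$ be the odd Jacobi theta function. It has simple zeros at $\ZZ+\tau\ZZ$, and
\[
\vt(x+1)=-\vt(x),\qquad \vt(x+\tau)=-\be(-x-\tau/2)\vt(x).
\]
Weights of tori are linear functions on Lie algebras. For a character $N=\sum[w]$ we put $c_1(N)=\sum w$, $e(N)=\prod w$, $\vt(N)=\prod\vt(w)$, and $N[w]$ is the twist of $N$ by $w$. The word \emph{generic} means outside a countable union of proper analytic subsets. We fix a generic $\hbar\in\CC$. We write $m_\pm=\max(\pm m,0)$. Cohomology has complex coefficients.

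\section{The main theorem}\label{sec:statement}

\subsection{Two varieties}

Let $T\subset G$ be a maximal torus. We identify $\ft$ with $\ft^*$ by the invariant form with $(\alpha,\alpha)=2$ for roots. Characters and cocharacters of $T$ are then the root lattice $\mathsf Q$ and the weight lattice $\mathsf P$. Put $\lambda=\sum\lambda_j$, and let $\mu\le\lambda$ be dominant.

Let $\cP$ be the set of sequences $p=(\mu_1,\dots,\mu_\ell)$ such that $\mu_j$ is a weight of $V(\lambda_j)$ and $\sum\mu_j=\mu$. We put $\sigma_j=\mu_1+\dots+\mu_j$. We assume throughout:
\begin{equation}\label{eq:E}
\text{for every $p\in\cP$, each $\mu_j$ lies in the Weyl group orbit of $\lambda_j$.}
\end{equation}
This is automatic if the $\lambda_j$ are minuscule.

Let $\Gr=G((t))/G[[t]]$, and let $G_1[t^{-1}]$ be the kernel of evaluation at $t=\infty$. Let $Y$ be the variety of sequences $(L_0,\dots,L_\ell)$ in $\Gr$ such that $L_0$ is the base point, $L_{j-1},L_j$ are in relative position $\le\lambda_j$, and $L_\ell\in G_1[t^{-1}]t^\mu$. It is projective over the slice $\overline{\mathcal W}{}^\lambda_\mu$. By \cite[Th.~2.9]{KWWY}, \eqref{eq:E} holds if and only if this slice has a symplectic resolution. In that case $Y$ is one, and the relative positions are exactly $\lambda_j$ everywhere on $Y$.

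The group $T\times\CC^\times$ acts on $Y$, the second factor by loop rotation, so that $e_\gamma t^n$ has weight $\gamma+n\hbar$. The $T$-fixed points are $L_j=t^{\sigma_j}$ for $p\in\cP$. Subtracting the tangent space of $\Gr^\mu$ from that of the convolution variety, we get
\begin{equation}\label{eq:tangent}
T_pY=\sum_{\gamma}\Bigl(\sum_j\ \sum_{(\sigma_{j-1},\gamma)\le n<(\sigma_j,\gamma)}[\gamma+n\hbar]-\sum_{0\le n<(\mu,\gamma)}[\gamma+n\hbar]\Bigr),
\end{equation}
where $\gamma$ runs over all roots. These weights come in pairs $w$, $-\hbar-w$. The determinant bundle gives line bundles $\mathcal D_j$ of $T$-weight $\sigma_j$ at $p$, and $\bigotimes\mathcal D_j$ is ample.

Next take $Q_0$-graded spaces $V$, $W$ with $\lambda-\mu=\sum(\dim V_i)\alpha_i$ and $W=\bigoplus_j\CC_j$, where the line $\CC_j$ sits at the vertex of $\lambda_j$. Let $\bM$ be the space of representations of the double of $Q$ on $V$, together with graded maps $I\colon W\to V$, $J\colon V\to W$. Let $\Psi$ be the moment map for $G_V=\prod\GL(V_i)$. For a regular $\theta\in\mathsf P$ we have the quiver variety
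\[
X_\theta=\fM_\theta(\lambda,\mu)=\Psi^{-1}(0)^{\theta\text{-stable}}/G_V .
\]
For $z\in\ft$ put $\cL_z=\sum_i(z,\alpha_i)\det V_i\in\operatorname{Pic}\otimes\CC$. Our convention is that $\cL_\theta$ is ample on $X_\theta$. For dominant $\theta$, stability means that the image of $I$ generates $V$.

The torus $A=(\CC^\times)^\ell$ acts on $\CC_j$ with weight $a_j$, and $\CC^\times$ acts on $\bM$ with weight $\hbar/2$. We have $X_\theta^A=\bigsqcup_{p\in\cP}\prod_j\fM_\theta(\lambda_j,\mu_j)$ \cite{Na-tensor}. The factors are connected, of dimension $(\lambda_j,\lambda_j)-(\mu_j,\mu_j)$. So \eqref{eq:E} says precisely that $X_\theta^A$ is finite, and then $X_\theta^A=\cP$. Tangent weights have the form $a_j-a_l+n\hbar/2$ with $j\ne l$, and come in pairs $w$, $\hbar-w$.

\subsection{Stable envelopes}\label{subsec:stab}

We treat both varieties at once, with the following notation.
\[
\begin{array}{c|c|c|c|c|c}
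Z&\text{torus }\mathsf A&\text{point of }\operatorname{Lie}\mathsf A&\text{cocharacter }\chi&h&\text{K\"ahler parameter }\cL\\ \hline
X_\theta&A&a&(1,2,\dots,\ell)&\hbar&\cL_z\\
Y&T&\zeta&-\theta&-\hbar&\sum_ja_j(\mathcal D_j-\mathcal D_{j-1})
\end{array}
\]
The K\"ahler parameter is generic. Let $N_p\subset T_pZ$ be the part which is negative on $\chi$. The attracting set $\fA\subset Z$ of $\chi$ is closed, and is a union of affine cells $\fA_p$. Order $\cP$ totally, refining the order by the $\chi$-weight of the ample bundle given above. Then $\bigcup_{r\le p}\fA_r$ is closed.

Let $\cH$ be the sheaf on $\operatorname{Lie}\mathsf A$ obtained from $H^*_{\mathsf A\times\CC^\times}(Z,Z\setminus\fA)$ by specializing $\hbar$ and extending scalars to holomorphic functions. It is free, and restriction to fixed points $s\mapsto(s(r))_r$ embeds it in $\cO^{\cP}$. The cell decomposition shows:
\begin{equation}\label{eq:filtration}
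\text{the values at $r$ of sections vanishing at all $r'>r$ form the ideal $e(N_r)\cO$.}
\end{equation}

A meromorphic function $f$ on $\operatorname{Lie}\mathsf A$ has \emph{multiplier} $\kappa\in(\operatorname{Lie}\mathsf A)^*$ if $f(x+\xi'+\tau\xi)=\be(\kappa(\xi))f(x)$ for all cocharacters $\xi,\xi'$. A nonzero holomorphic function with multiplier $\kappa$ exists only if $\kappa$ is an integral combination of characters and $\tau$ times characters. Put
\[
\kappa_p=\bigl(c_1(\cL|_p)-\tfrac h2c_1(N_p)\bigr)\big|_{\operatorname{Lie}\mathsf A}.
\]

\begin{Definition}\label{def:stab}
The \emph{elliptic stable envelope} of $p$ is a global section $s_p$ of $\cH$ such that
\begin{enumerate}
\item[(a)] $\St(p,r):=s_p(r)/\vt(N_r)$ has multiplier $\kappa_p-\kappa_r$ for every $r$;
\item[(b)] $\St(p,p)=1$.
\end{enumerate}
\end{Definition}

\begin{Lemma}\label{lem:unique}
A global section $s$ of $\cH$ satisfying \textup{(a)} vanishes at all $r>p$. The ratio $s(p)/\vt(N_p)$ is constant, and determines $s$.
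\end{Lemma}

\begin{proof}
Let $r$ be maximal with $s(r)\ne0$. By \eqref{eq:filtration}, $s(r)/\vt(N_r)$ has no pole along $w=0$ for $w\in N_r$. Each $w$ is primitive on the cocharacter lattice, so (a) excludes poles along the translates as well. As $\cL$ is generic, this forces $r=p$, and then the ratio is constant.
\end{proof}

Let us compare this with \cite{AO,Ok1}. Condition (a) says that translation by $\tau\xi$ multiplies $s_p(r)$ by $\be(\kappa_p(\xi))$ times
\begin{equation}\label{eq:automorphy}
\be\bigl(-c_1(\cL|_r)(\xi)\bigr)\prod_{\{w,h-w\}}(-1)^{m}\,\be\bigl(-m^2\tau/2-m(w-h/2)\bigr),\qquad m=w(\xi),
\end{equation}
the product being over pairs of tangent weights. If $Z$ has a polarization $T^{1/2}$, this is the factor of automorphy of the line bundle $\Theta(T^{1/2})\otimes\mathcal U$ of \cite{AO}, with the origin of the K\"ahler parameter moved by $\frac h2\det T^{1/2}$. By \cite{AO} and \cite[Th.~1]{Ok1}, for an isolated fixed point $p$, a twist $\cS_p$ of this bundle by a bundle from the base has a unique section which is supported on the full attracting set of $p$ and equals $\vt(N_p)$ at $p$. Its pullback to $\operatorname{Lie}\mathsf A$ satisfies Definition~\ref{def:stab}. Thus $s_p$ exists on $X_\theta$, and is the usual stable envelope. Definition~\ref{def:stab} states the same axioms without choosing a polarization.

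\subsection{Mirror symmetry}

We add superscripts $X$, $Y$ and the subscript $\theta$ to the notation above. Explicit signs $\eta_\theta\colon\cP\to\{\pm1\}$ are defined in \eqref{eq:eta}.

\begin{Theorem}\label{thm:main}
Assume \eqref{eq:E}. Elliptic stable envelopes of $Y$ exist. Put $\zeta=z-\hbar\mu/2$. Then for every regular $\theta$ and all $p,r\in\cP$,
\[
\St^X_\theta(p,r)=\eta_\theta(p)\,\eta_\theta(r)\,\St^Y_\theta(r,p).
\]
\end{Theorem}

The class in the next statement is the \emph{duality interface} of Aganagic and Okounkov.

\begin{Corollary}\label{cor:interface}
There is a global section $\mathfrak m$ of the sheaf $\cH^X\boxtimes\cH^Y$ attached to $X_\theta\times Y$, holomorphic in all of $(a,z)$, such that
\[
\mathfrak m|_{X_\theta\times\{p\}}=\eta_\theta(p)\,\vt(N^Y_p)\,s^X_p,\qquad
\mathfrak m|_{\{r\}\times Y}=\eta_\theta(r)\,\vt(N^X_r)\,s^Y_r .
\]
\end{Corollary}

\begin{Remark}
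To illustrate the conventions, take type $A_2$, the two fundamental weights, $\mu=0$ and dominant $\theta$. Then $X_\theta$ resolves $\CC^2/(\ZZ/3)$ and $Y=T^*\mathbb P^2$. Let $p$, $r$ have $\mu_1$ highest and lowest respectively. With $z_i=(z,\alpha_i)$ and $b=a_1-a_2-\hbar/2$, both sides of the theorem are
\[
\frac{\vt(\hbar)\,\vt(z_1+\hbar)\,\vt(b+z_1+z_2)}{\vt(b)\,\vt(z_1)\,\vt(z_1+z_2)} .
\]
\end{Remark}

\section{Weights and signs}\label{sec:weights}

\subsection{Blocks}\label{subsec:blocks}

Let $\beta$ be a positive root. Two elements $(\mu_j)$, $(\mu'_j)$ of $\cP$ are in the same \emph{$\beta$-block} if $\mu_j-\mu_j'\in\ZZ\beta$ for all $j$. By \eqref{eq:E} we then have $\mu'_j\in\{\mu_j,s_\beta\mu_j\}$. Put $k=k_\beta(p)=\sum_j(\mu_j,\beta)_-$.

\begin{Lemma}\label{lem:block}
If $k=0$, the block of $p$ is $\{p\}$. If $k>0$, then $(\mu_j,\beta)\in\{0,\pm1\}$ for all $j$.
\end{Lemma}

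\begin{proof}
The first assertion follows from $\sum\mu_j=\sum\mu'_j$. If $k>0$, both signs occur among the $(\mu_j,\beta)$, as $(\mu,\beta)\ge0$. Suppose $(\mu_j,\beta)>0>(\mu_l,\beta)$. Replacing $\mu_j,\mu_l$ by $\mu_j-\beta,\mu_l+\beta$ gives an element of $\cP$. By \eqref{eq:E} the lengths are unchanged, so the two pairings are $1$ and $-1$.
\end{proof}

If $k>0$, call $j$ \emph{active} when $(\mu_j,\beta)\ne0$, and let $n$ be the number of active indices. Then $n-2k=(\mu,\beta)$, and $p\mapsto S=\{j\mid(\mu_j,\beta)=-1\}$ identifies the block with the set of $k$-element subsets of the active indices. We number these by $1,\dots,n$ in order when we apply \S\ref{sec:A1}. A block with $k=0$ is treated as the case $n=k=0$. In either case let $\nu_j$ be the element of $\{\mu_j,s_\beta\mu_j\}$ with $(\nu_j,\beta)\ge0$.

By a \emph{wall crossing} we mean a triple $(\theta,\theta',\beta)$, where $\theta,\theta'$ lie in adjacent chambers and $\beta$ is a positive root with $(\theta,\beta)>0>(\theta',\beta)$. Put
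\[
f_\theta(\nu)=\sum_{(\theta,\gamma)>0}(\nu,\gamma)_-\,\gamma .
\]
Since $\beta$ is simple for $\theta$,
\begin{equation}\label{eq:f}
f_\theta(s_\beta\nu)=f_\theta(\nu)+\bigl((\nu,\beta)-(f_\theta(\nu),\beta)\bigr)\beta\qquad\text{if }(\nu,\beta)\ge0 .
\end{equation}
We attach to a block the \emph{local parameters}
\begin{equation}\label{eq:local}
z'=(z,\beta),\qquad\zeta'=(\zeta,\beta),\qquad a'_j=a_j+\tfrac\hbar2(f_\theta(\nu_j),\beta)\quad(j\text{ active}).
\end{equation}
The shifts in $a_j'$ will appear on $X_\theta$ and on $Y$ for quite different reasons.

\subsection{Signs}

Choose an integral bilinear form on $\mathsf Q$ with $\langle x,y\rangle+\langle y,x\rangle=(x,y)$. For $\nu\in\mathsf P$ let $\nu^+$ be its dominant conjugate, and $v(\nu)=\nu^+-\nu$.

\begin{Lemma}\label{lem:b}
There is a function $b\colon\mathsf P\to\ZZ/2$ with the following property. Put $b_\theta(\nu)=b(\nu)+\sum_{\gamma>0,\,(\theta,\gamma)<0}(\nu,\gamma)_-$. For each root $\gamma$ which is simple for $\theta$, there is a constant $c_\gamma=c_\gamma(\theta)$ such that
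\begin{equation}\label{eq:b}
b_\theta(s_\gamma\nu)-b_\theta(\nu)\equiv m\bigl(\langle\gamma,v(\nu)\rangle+c_\gamma\bigr)+m_-,\qquad m=(\nu,\gamma).
\end{equation}
\end{Lemma}

\begin{proof}
The right hand side lifts $s_\gamma$ to an involution of $\mathsf P\times\ZZ/2$. Lifts for orthogonal roots commute. Suppose $(\beta,\gamma)=-1$, and put $x=(\nu,\beta)$, $y=(\nu,\gamma)$, $m=x+y$. Applying $s_\beta,s_\gamma,s_\beta$ subtracts $x\beta$, $m\gamma$, $y\beta$ from $\nu$. The total increment is
\begin{equation}\label{eq:braid}
m\bigl(\langle\beta+\gamma,v(\nu)\rangle+c_\beta+c_\gamma\bigr)+mx\langle\gamma,\beta\rangle+my\langle\beta,\gamma\rangle+xy+x_-+y_-+m_- .
\end{equation}
This is symmetric in $\beta,\gamma$, so the braid relations hold. Take dominant $\theta$ and $c_\gamma=0$. The stabilizer of a dominant weight is generated by simple reflections with $m=0$, and their increments vanish. So there is a unique $b$ which satisfies \eqref{eq:b} and vanishes on dominant weights.

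Now let $(\theta,\theta',\beta)$ be a wall crossing, so that $b_{\theta'}=b_\theta+(\cdot,\beta)_-$. The simple roots for $\theta'$ are $-\beta$, the old ones orthogonal to $\beta$, and the sums $\beta+\gamma$ as above. For the first two kinds \eqref{eq:b} is immediate. For the third we add $y_++x_-$ to \eqref{eq:braid}, since $(s_{\beta+\gamma}\nu,\beta)=-y$. Using $\langle\beta,\gamma\rangle\equiv\langle\gamma,\beta\rangle+1$ and $my+xy\equiv y_++y_-$, we get \eqref{eq:b} with the constant $c_\beta+c_\gamma+\langle\gamma,\beta\rangle$.
\end{proof}

Writing $v_j=\lambda_j-\mu_j$, we define
\begin{equation}\label{eq:eta}
\eta_\theta(p)=(-1)^{\sum_jb_\theta(\mu_j)+\sum_{j<l}(\langle v_j,v_l\rangle+(\lambda_j,v_l))}.
\end{equation}
For $S\subset\{1,\dots,n\}$ put $\epsilon(S)=(-1)^{\sum_{j\in S}j}$.

\begin{Lemma}\label{lem:sign}
For a wall crossing, $\eta_{\theta'}=(-1)^{k_\beta}\eta_\theta$. On each $\beta$-block, $\eta_\theta$ is a constant multiple of $\epsilon$.
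\end{Lemma}

\begin{proof}
The first assertion holds by definition. Let $j<l$ be consecutive active indices with $(\mu_j,\beta)=1=-(\mu_l,\beta)$, and replace $v_j,v_l$ by $v_j+\beta,v_l-\beta$. We must show that the exponent in \eqref{eq:eta} changes parity. The terms involving a third index $d$ change by $(\mu_d,\beta)=0$ modulo $2$ if $j<d<l$, and by $0$ otherwise. The term of the pair $(j,l)$ changes by $\langle\beta,v_j\rangle+\langle\beta,v_l\rangle$ modulo $2$, as $(\lambda_j,\beta)=1+(v_j,\beta)$. By \eqref{eq:b}, $b_\theta(\mu_j)+b_\theta(\mu_l)$ changes by the same quantity plus $1$.
\end{proof}

\section{Type $A_1$}\label{sec:A1}

Let $G=\operatorname{PGL}_2$, $\dim W=n$, $\dim V=k$. Mirror symmetry in this case is due to \cite{RSVZ1}. We need its exact form for both chambers, so we give a proof on the slice itself.

Write $X_+$ ($I$ surjective) and $X_-$ ($J$ injective) for the two quiver varieties. We identify elements of $\ft$ with their pairings with the positive root. Thus $\zeta=z-(n-2k)\hbar/2$. For a $k$-element subset $S$ put $u_j=\zeta+\hbar\sigma_j$.

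\subsection{Weight functions}

Let $\Omega$ be the space of symmetric entire functions $\omega(y_1,\dots,y_k)$ such that
\begin{itemize}
\item $y_1\mapsto y_1+1$ and $y_1\mapsto y_1+\tau$ multiply $\omega$ by $(-1)^n$ and by $(-1)^n\be\bigl(-n\tau/2-\sum_j(y_1-a_j)-z\bigr)$ respectively;
\item if $k\ge2$, then $\omega$ vanishes on $y_1=a_j-\hbar/2$, $y_2=a_j+\hbar/2$ for every $j$.
\end{itemize}
The second condition is the \emph{wheel condition}. The first says that $\omega/\prod_{c\ne d}\vt(y_c-y_d+\hbar)$ has the factor of automorphy \eqref{eq:automorphy} in the Chern roots $y_c$ of $V$. Let $\ev^\pm_R\omega$ be the value of this ratio at $y=(a_j\mp\hbar/2)_{j\in R}$, that is, at the fixed point $R$ of $X_\pm$. Put $\ev^\pm=(\ev^\pm_R)_R$.

For $S=\{j_1<\dots<j_k\}$, the weight function of Tarasov and Varchenko \cite{TV} is the sum over permutations of the variables
\begin{gather*}
\omega_S=\operatorname{Sym}\Bigl(\prod_c\phi_{j_c}(y_c)\prod_{c<d}\frac{\vt(y_d-y_c+\hbar)}{\vt(y_c-y_d)}\Bigr),\\
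\phi_j(y)=\vt(y-a_j+u_j+\tfrac\hbar2)\prod_{l<j}\vt(a_l-y+\tfrac\hbar2)\prod_{l>j}\vt(y-a_l+\tfrac\hbar2).
\end{gather*}
The following facts are standard \cite{TV,AO,FRV}. They hold for all $k\le n$.

\begin{Lemma}\label{lem:weight}
\textup{(1)} The $\omega_S$ form a basis of $\Omega$, and $\ev^+\colon\Omega\to\CC^{\binom nk}$ is bijective.

\textup{(2)} $\ev^+\omega_S=\prod_{j\in S}\vt(u_j)\,s_S^{X_+}$ and $\ev^-\omega_S=\prod_{j\in S}\vt(u_j+\hbar)\,s_S^{X_-}$.

\textup{(3)} Let $\widetilde\omega_S$ be obtained from $\omega_S$ by exchanging $a_j$ and $a_{j+1}$. If $S$ contains both or neither of $j,j+1$, then $\widetilde\omega_S=\omega_S$. Otherwise let $S'$ be obtained from $S$ by exchanging $j,j+1$. Then
\begin{gather*}
\widetilde\omega_S=\mathsf f(v)\,\omega_S-\mathsf g(v)\,\omega_{S'},\\
\mathsf f(v)=\frac{\vt(\hbar)\vt(v-b)}{\vt(b+\hbar)\vt(v)},\qquad
\mathsf g(v)=\frac{\vt(b)\vt(v+\hbar)}{\vt(b+\hbar)\vt(v)},
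\end{gather*}
where $b=a_j-a_{j+1}$, and $v=u_{j-1}$ if $j+1\in S$, $v=-u_{j-1}$ if $j\in S$.
\end{Lemma}

\begin{proof}
(1) The poles at $y_c=y_d$ cancel in the sum. The two conditions hold term by term; use $\sigma_{j_c}=j_c-2c$. The matrix $(\ev^+_R\omega_S)$ is triangular with nonzero diagonal. Suppose $\ev^+\omega=0$. We show by descending induction on $|R|$ that $\omega$ vanishes once $|R|$ variables are set to $a_j-\hbar/2$, $j\in R$. In the next variable it has zeros at $a_j-\hbar/2$ for $j\notin R$ by induction, and at $a_j+\hbar/2$ for $j\in R$ by the wheel condition. The sum of the $n$ zeros of a nonzero function with our automorphy depends on $z$, which is generic. So the function vanishes.

(2) Filter $W$ by $\bigoplus_{j\ge l}\CC_j$. Consider filtrations of $V$ with jumps at $S$, together with $I,J$ preserving the filtrations. This is a vector bundle over the flag variety of $V$, and $IJ$ is a section of the bundle of filtered endomorphisms. Multiply the Euler class of this section by $\prod_c\vt(y_c-a_{j_c}+u_{j_c}+\hbar/2)$, and push forward to $\bM$. The result is $\vt(\hbar)^k\omega_S$, supported where $IJ=0$ and $JI$ is strictly triangular. Hence $\ev^\pm\omega_S$ is a section of $\cH$. The automorphy in $a$ and the value at $S$ are read off from the formula.

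(3) Symmetrizing first in the variables attached to $j,j+1$ reduces this to $n=2$. For $k=1$, compare the two sides at $y=a_2-\hbar/2$ and $y=a_1+\hbar/2$. For $k=2$, use (1) and $\ev^+\omega_S=\vt(u_1)\vt(u_2)$.
\end{proof}

\subsection{The slice}

Suppose $2k\le n$. By \eqref{eq:tangent}, $N_S^Y$ is $\sum_{j\in S}[u_j]$ for the chamber $+$, and $\sum_{j\in S}[-\hbar-u_j]$ for the chamber $-$.

\begin{Proposition}\label{prop:A1}
Stable envelopes of $Y$ exist, and $\St^X_\pm(S,R)=\epsilon(S)\epsilon(R)\St^Y_\pm(R,S)$.
\end{Proposition}

\begin{proof}
Put $F_R(S)=\epsilon(S)\ev^\pm_R\omega_S$. It is entire in $\zeta$. Each term of $F_R(S)/\vt(N_S^Y)$ has multiplier $\sum_{j\in S}a_j-\sum_{j\in R}a_j=\kappa_R-\kappa_S$. By Lemmas~\ref{lem:unique} and \ref{lem:weight}(2), it suffices to show that $F_R$ is a section of $\cH^Y$. This is a condition only near $\zeta\in\ZZ\hbar$.

Let $\iota\colon D\to Y$ be the inclusion of the divisor $L_{j+1}=L_{j-1}$. Forgetting $L_j,L_{j+1}$ gives a $\mathbb P^1$-bundle $\pi$ from $D$ to the variety $Y$ for $(n-2,k-1)$. At a fixed point of $D$, the fiber has the tangent weight $v$ of Lemma~\ref{lem:weight}(3), and the normal weight of $D$ is $-\hbar-v$.

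Define $\mathsf RF(S)=\mathsf f(v)F(S)+\mathsf g(v)F(S')$ for $S\in D$, and $\mathsf RF(S)=F(S)$ otherwise. Regarding $v$ as the Chern class of the relative tangent bundle, we have
\[
\mathsf R=1+\iota_*\Bigl(\frac{\mathsf f(v)+\mathsf g(v)-1}{-\hbar-v}-\frac{v\,\mathsf g(v)}{-\hbar-v}\,\pi^*\pi_*\Bigr)\iota^* .
\]
The poles of $\mathsf f$ and $\mathsf g$ at $0$ cancel, and $\mathsf f(-\hbar)=1$, $\mathsf g(-\hbar)=0$. So both fractions are holomorphic near $v\in\ZZ\hbar$. The set $\fA$ is defined by a condition on $L_n$, which these correspondences do not change. Therefore $\mathsf R$ preserves $\cH^Y$ near $\ZZ\hbar$.

By Lemma~\ref{lem:weight}(3), $\mathsf RF_R$ is $F_{R'}$ with $a_j,a_{j+1}$ exchanged, where $R'$ is $R$ with $j,j+1$ exchanged. So it is enough to treat a single $R$.

For the chamber $+$ take $R=\{n-k+1,\dots,n\}$. Any other $S$ has an index $j$ with $j\in S$, $j+1\notin S$. Then $\fA_S$ contains a fiber of $\pi$ with $S'$ removed, and is not closed. Some cell is closed, hence $\fA_R$ is. On the other hand $F_R(S)=0$ for $S\ne R$, and $F_R(R)$ is a constant times $\vt(N_R^Y)$. So $F_R$ is a holomorphic multiple of the class of $\fA_R$. For the chamber $-$ use $R=\{1,\dots,k\}$.
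\end{proof}

\section{Torus action on slices}\label{sec:torus}

\subsection{Fixed points of smaller tori}

Let $\beta$ be a positive root. The fixed point set of the torus $\ker\beta$ in $\Gr$ is the affine Grassmannian of the Levi subgroup with roots $\pm\beta$. Taking fixed points in the definition of $Y$, we obtain convolution diagrams for this subgroup with coweights $\nu_j$ (cf.\ \cite{Kr,Da}). By Lemma~\ref{lem:block}, the components $Y_B$ of $Y^{\ker\beta}$ correspond to $\beta$-blocks $B$, and $Y_B$ is the slice of \S\ref{sec:A1} for $(n,k)$. The torus $T$ acts on it through $\beta$. Let $\cH_B$ be the sheaf on $\ft$ attached to $Y_B$ and $Y_B\cap\fA$.

We will use the following property of simply-laced root systems:
\begin{equation}\label{eq:rank2}
\text{two linearly independent roots are part of a basis of $\mathsf Q$.}
\end{equation}
Indeed the roots in their span form a parabolic subsystem of type $A_2$ or $A_1\times A_1$. Its root lattice is a direct summand, and is generated by any two independent roots in it.

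\subsection{Existence}

\begin{Proposition}\label{prop:exist}
Elliptic stable envelopes of $Y$ exist.
\end{Proposition}

\begin{proof}
We follow the inductive method of \cite{Ok1}, outside a set of codimension three. Fix $p$, and put $\Gamma=\mathsf P+\tau\mathsf P$, $\cE=\ft/\Gamma$. Translations, combined with the nowhere vanishing factors of automorphy, give an action $\rho$ of $\Gamma$ on $\cO^\cP$ whose invariants are the tuples satisfying Definition~\ref{def:stab}(a). We have $\cH=\cO^\cP$ outside the finitely many hyperplanes $w=0$, where $w$ is a tangent weight. Hence $\bigcap_{\xi\in\Gamma}\rho_\xi\cH$ is a locally finite intersection. It descends to a coherent sheaf $\cF$ on $\cE$.

Call $\zeta$ \emph{good} if $w(\zeta)\in\ZZ+\tau\ZZ$ implies $w(\zeta)=0$ for every tangent weight $w$.

\begin{Claim}
The stalk of $\cF$ at the image of a good point $\zeta$ is $\cH_\zeta$.
\end{Claim}

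We must show $\cH\subset\rho_\xi\cH$ near $\zeta$. Both are free, so we may ignore codimension two. It is enough to look at a generic point of the $\xi$-translate of a hyperplane $\gamma+n\hbar=0$, when this translate contains $\zeta$. Goodness gives $(\gamma,\xi)=0$. By the localization theorem, $\cH=\bigoplus_B\cH_B$ at such a point and at its translate, where $B$ runs over the blocks for $\pm\gamma$. The sheaf $\cH_B$ is invariant under translation along $\ker\gamma$.

For a cocharacter $\xi$ of $\ker\gamma$, choose in \eqref{eq:automorphy} the member of each pair with $m\ge0$. The weights with a given $m$ are the Chern roots of a subbundle of $TY|_{Y_B}$, and $c_1(\cL|_r)(\xi)$ is constant on $B$. So \eqref{eq:automorphy} is a constant times the exponential of an equivariant Chern class on $Y_B$, and preserves $\cH_B$. The factor $\prod(-1)^m$ for translation by $\xi$ is constant on $B$. This proves the claim.

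Let $\cE^\circ\subset\cE$ be the complement of the locus where three tangent weights with independent roots lie in $\ZZ+\tau\ZZ$. Every point of $\cE^\circ$ has a good lift. In fact, by \eqref{eq:rank2} we can make a maximal independent set of the weights in question vanish. The others then take values in $\ZZ\hbar\cap(\ZZ+\tau\ZZ)=0$.

By the claim and \eqref{eq:filtration}, $\cF|_{\cE^\circ}$ has a filtration whose quotients are, through $s\mapsto s(r)/\vt(N_r)$, the line bundles of functions with multiplier $\kappa_p-\kappa_r$. For $r=p$ this bundle is trivial. For $r\ne p$ it is a nontrivial element of $\operatorname{Pic}^0(\cE)$, and has no cohomology. Removing an analytic subset of codimension at least three does not change $H^0$ and $H^1$ of a line bundle. So $\cF$ has a section over $\cE^\circ$ with $s(p)=\vt(N_p)$. As $\cH$ is free, it extends over $\ft$ by Hartogs' theorem.
\end{proof}

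\subsection{Crossing a wall}

Let $(\theta,\theta',\beta)$ be a wall crossing.

\begin{Proposition}\label{prop:Y}
\textup{(1)} On a $\beta$-block, $\St^Y_\theta$ and $\St^Y_{\theta'}$ are the matrices $\St^Y_+$ and $\St^Y_-$ of type $A_1$ with the local parameters \eqref{eq:local}.

\textup{(2)} If $r$ lies in a block $B$, then $s_{r,\theta'}$ is a linear combination of the $s_{r',\theta}$, $r'\in B$, with meromorphic coefficients.
\end{Proposition}

\begin{proof}
Take $\theta_0$ in the interior of the common wall. The attracting set of $-\theta_0$ is filtered by affine bundles over the $Y_B$, which orders the blocks. For both $\theta$ and $\theta'$, the cell of $r\in B$ is the inverse image of its cell in $Y_B$. Let $N'$ be the negative part of the normal bundle of $Y_B$. It is the same for both chambers. The restriction of $\kappa_r$ to $\ker\beta$ depends only on the block of $r$, and is also the same for both.

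(1) The class $s_r$ vanishes on higher blocks. So near $Y_B$ it is supported in the inverse image of $Y_B\cap\fA$ in the affine bundle, and $s_r|_B\in e(N')\cH_B$. The ratio $g=s_r|_B/\vt(N')$ is thus a meromorphic section of $\cH_B$ with no pole along $w=0$ for $w\in N'$. It is periodic under $\Gamma\cap\ker\beta$. By \eqref{eq:rank2}, each $w\in N'$ is primitive on $\mathsf P\cap\ker\beta$. Hence $g$ has no poles, and therefore depends only on $\zeta'$.

It remains to compare multipliers. By \eqref{eq:tangent}, $c_1(N_p)|_\ft=\sum_jf_\theta(\mu_j)-f_\theta(\mu)$. So up to a constant
\[
\kappa_p=\sum_j\bigl(a_j\mu_j+\tfrac\hbar2f_\theta(\mu_j)\bigr).
\]
By \eqref{eq:f}, replacing $\nu_j$ by $\nu_j-\beta$ adds $-(a'_j-\hbar/2)\beta$ to this. Thus $\kappa_S=-\sum_{j\in S}a'_j\beta$ up to a constant on $B$. Passing to $\theta'$ only adds $-k\hbar\beta$. Hence $g$ is the stable envelope of type $A_1$.

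(2) Choose coefficients $c_{r'}$ so that $d=s_{r,\theta'}-\sum_{r'\in B}c_{r'}s_{r',\theta}$ vanishes on $B$. By (1) they depend only on $\zeta'$. Fix a generic value of $\zeta'$. Then $d$ is a holomorphic class supported on the attracting set of $-\theta_0$. Suppose $d(p)\ne0$, with $p$ in the highest possible block. Then $d(p)$ is divisible by $e(N'_p)$. As in (1), $d(p)/\vt(N'_p)$ is holomorphic along $\ker\beta$, where it has multiplier $\kappa_r-\kappa_p$. This is impossible, since $p\notin B$ and $a$ is generic.
\end{proof}

\section{Change of the stability parameter}\label{sec:stability}

We prove the counterpart of Proposition~\ref{prop:Y} for quiver varieties. Fix a wall crossing $(\theta,\theta',\beta)$.

\begin{Theorem}\label{thm:X}
\textup{(1)} On a $\beta$-block, $\St^X_\theta$ and $\St^X_{\theta'}$ are the matrices $\St^X_+$ and $\St^X_-$ of type $A_1$ with the local parameters \eqref{eq:local}.

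\textup{(2)} There is a matrix $F$, block diagonal for the $\beta$-blocks, such that for all $p,r\in\cP$
\[
(-1)^{k_\beta(p)}\vt(N^Y_{p,\theta'})\,s^X_{p,\theta'}(r)=\sum_{r'}\vt(N^Y_{p,\theta})\,s^X_{p,\theta}(r')\,F(r',r).
\]
\end{Theorem}

Reflection functors \cite{Na-reflect,Ma} give isomorphisms $\fM_\theta(\lambda,\mu)\cong\fM_{w\theta}(\lambda,w\mu)$ for $w$ in the Weyl group. They are $A\times\CC^\times$-equivariant and send $(\mu_j)$ to $(w\mu_j)$. The $A$-weight of $\cL_z$ at $p$ is $\sum a_j(z,\lambda_j-\mu_j)$, so they preserve stable envelopes if $z$ is replaced by $wz$. In this section we may therefore assume that $\theta$ is dominant and $\beta=\alpha_i$, at the cost of the dominance of $\mu$.

Let $\theta_0$ lie in the interior of the wall, and let $\bM^{\mathrm{ss}}$ be the $\theta_0$-semistable locus. It contains the stable loci for $\theta$ and $\theta'$. Both $X_\theta$ and $X_{\theta'}$ map to $X_{\theta_0}$.

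\subsection{The local model}\label{subsec:model}

Let $\nu$ be conjugate to $\lambda_j$, and let $x(\nu)$ be the unique point of $\fM_\theta(\lambda_j,\nu)$. For a vertex $d$ we have the complex
\begin{equation}\label{eq:complex}
V_d[-\hbar/2]\longrightarrow W_d\oplus\bigoplus_{d'\text{ adjacent to }d}V_{d'}\longrightarrow V_d[\hbar/2].
\end{equation}
The second map is surjective by stability. Suppose $m=(\nu,\alpha_d)\ge0$. Then the first map is injective, since otherwise a quotient of $x(\nu)$ would show that $\nu+\alpha_d$ is a weight of $V(\lambda_j)$. Let $C_d(\nu)$ be the middle cohomology. It has dimension $m$.

\begin{Lemma}\label{lem:C}
$c_1(C_d(\nu))=ma_j+\frac\hbar2(f_\theta(\nu),\alpha_d)$.
\end{Lemma}

\begin{proof}
By \eqref{eq:complex} this follows from
\[
\sum_dc_1(V_d)\,\alpha_d=a_j(\lambda_j-\nu)-\tfrac\hbar2f_\theta(\nu),
\]
which we prove by induction from $\nu=\lambda_j$. The point $x(s_d\nu)$ is obtained by replacing $V_d[\hbar/2]$ with the cokernel of the first map in \eqref{eq:complex}. This increases $c_1(V_d)$ by $c_1(C_d(\nu))-m\hbar/2$. By \eqref{eq:f}, the right hand side changes by the same multiple of $\alpha_d$.
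\end{proof}

For a block $B$, the direct sum $x^0=\bigoplus_jx(\nu_j)$ is $\theta_0$-stable. Let $E_B$ be the tangent space of the quiver variety at $x^0$. Let $x_B\in\bM^{\mathrm{ss}}$ be the sum of $x^0$ and $k$ copies of the simple module at $i$. Its orbit is closed in $\bM^{\mathrm{ss}}$, with stabilizer $\GL_k$. The points of $B$, in either $X_\theta$ or $X_{\theta'}$, are the fixed points lying over $[x_B]\in X_{\theta_0}$.

We use the local normal form of the moment map \cite[\S\S3.2--3.3]{Na-qaff}, \cite[\S2.7]{Na-branch}. A neighborhood of the orbit of $x_B$ is isomorphic to a neighborhood of the zero section in
\begin{equation}\label{eq:normal}
G_V\times_{\GL_k}(\mathfrak q\times\bM_B\times E_B),\qquad \Psi(1,\xi,I,J,e)=\xi+IJ .
\end{equation}
Here $\mathfrak q$ is the orthogonal complement of $\mathfrak{gl}_k$ in $\operatorname{Lie}G_V$, and $\bM_B$ is the space $\bM$ of type $A_1$ for $\CC^k$ with framing $\bigoplus_jC_i(\nu_j)$. The isomorphism is constructed from a slice and Moser's argument. So it can be chosen equivariant for the maximal compact subgroup of $A\times\CC^\times$, lifted so as to fix $x_B$. Stability for $\theta$ and $\theta'$ becomes surjectivity of $I$ and injectivity of $J$ respectively.

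By Lemma~\ref{lem:C}, if $k>0$ the framing of $\bM_B$ has exactly the weights $a'_j$. Thus near the fibers over $[x_B]$, the varieties $X_\theta$ and $X_{\theta'}$ are $X_+\times E_B$ and $X_-\times E_B$, with the local parameters \eqref{eq:local}.

\begin{proof}[Proof of Theorem~\ref{thm:X}\textup{(1)}]
Let $p\in B$. The support of $s_p$ is a union of cells. Those from other blocks have strictly smaller $\chi$-weight of $\cL_{\theta_0}$, which is ample on $X_{\theta_0}$. So their closures miss the fiber over $[x_B]$. Near this fiber $s_p$ is therefore supported on the product of the attracting sets in $X_\pm$ and in $E_B$. By the Thom isomorphism it is $\vt(E_B^-)$ times a class on $X_\pm$ supported on the attracting set, where $E^-_B$ is the negative part. Neither $E_B$ nor the spaces $V_d$, $d\ne i$, contribute to $\kappa_p-\kappa_r$ for $r\in B$. So this class is the stable envelope for $z'$.
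\end{proof}

\subsection{Extension over the semistable locus}

The bundle $\cS_p$ of \S\ref{subsec:stab} is given by a formula in tautological bundles, so it is defined on the $G_V\times A\times\CC^\times$-equivariant elliptic cohomology of a point. Its factor of automorphy in the Chern roots of $V$ is \eqref{eq:automorphy} for the virtual tangent space $\bM-\mathfrak g_V-\mathfrak g_V[\hbar]$, where $\mathfrak g_V=\operatorname{Lie}G_V$.

Let $\mathfrak Z\subset\Psi^{-1}(0)\cap\bM^{\mathrm{ss}}$ consist of points whose image in the affine quotient is attracted to $0$ by $\chi$. Consider an equivariant elliptic class on $\bM^{\mathrm{ss}}$ with support in $\mathfrak Z$ and values in $\cS_p\otimes\Theta(\mathfrak g_V[\hbar])$. On a stable locus $\Psi$ is a submersion. So the Thom isomorphism turns it into sections of $\cS_p$ on $X_\theta$ and on $X_{\theta'}$, supported on the attracting sets. We call them its \emph{reductions}.

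\begin{Lemma}\label{lem:extension}
There is such a class $\tilde s$ whose reduction to $X_\theta$ is $s_{p,\theta}$.
\end{Lemma}

\begin{proof}
Add a framing space $W'$ of dimension $\dim V_i$ at the vertex $i$, with maps $I'$, $J'$. Let $\widehat X$ be the resulting quiver variety for $\theta$. We let $A$ act trivially on $W'$. The point $p$, with $I'=J'=0$, is an isolated $A$-fixed point of $\widehat X$. Its negative tangent space is $N_p+K|_p$, where $K=\Hom(V_i,W')[\hbar/2]$.

Let $\hat s$ be its stable envelope with values in $\cS_p\otimes\Theta(K)$, equivariant also for a maximal torus of $\GL(W')$. By uniqueness it is invariant under the Weyl group, so it is $\GL(W')$-equivariant. It is supported on the set $\widehat{\mathfrak Z}$ of points attracted to $0$ in the affine quotient.

The set $\widehat{\mathfrak Z}$ is the attracting set of the cocharacter $(N\chi,-1)$ of $A\times\CC^\times$ for $N\gg0$, whose fixed locus is projective. So it is filtered by affine bundles over smooth projective varieties, as are its fixed point sets. The cohomology with support in $\widehat{\mathfrak Z}$ is therefore torsion free, and injects into that of $\widehat X$. We regard $\hat s$ as a class with this support.

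On $\widehat{\mathfrak Z}$ every composite of maps from $W\oplus W'$ to $W'$ vanishes, because its $\chi$-weight is not positive. As $I,I'$ generate $V$, we get $J'=0$ there.

Restrict $\hat s$ to the open set where $I'$ is invertible and the original maps lie in $\bM^{\mathrm{ss}}$. We identify $W'$ with $V_i[\hbar/2]$ by $I'$. Then $\GL(W')$ becomes $\GL(V_i)$, and the equation at $i$ reads $J'=-\Psi_i$. So we obtain a $G_V$-equivariant class on the smooth subvariety $\{\Psi_d=0,\ d\ne i\}$ of $\bM^{\mathrm{ss}}$, with support in $\mathfrak Z$. Let $\tilde s$ be its pushforward to $\bM^{\mathrm{ss}}$.

On the open subset of $\widehat X$ where $I$ alone generates $V$, the section $J'$ of $K$ cuts out transversally the vector bundle $\Hom(W',V_i)$ over $X_\theta$. The Thom isomorphism sends $\hat s$ to a class on this bundle whose value at $p$ is $\vt(N_p)$. By uniqueness it is the pullback of $s_{p,\theta}$. Restricting to invertible $I'$, we get the assertion.
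\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:X}\textup{(2)}]
The $A$-weights of $V$ and of the tangent space at $r\in\cP$ are the same on $X_\theta$ and $X_{\theta'}$. So the $\kappa_r$ agree. By Lemma~\ref{lem:unique}, the reduction of $\tilde s$ to $X_{\theta'}$ is $D_ps_{p,\theta'}$ for a scalar $D_p$ independent of $a$.

Let $B$ be any block. Restrict $\tilde s$ to the slice in \eqref{eq:normal}, and apply the Thom isomorphism along $\mathfrak q$. We get an equivariant class on a ball in $\bM_B\times E_B$, supported on $IJ=0$. For fixed generic $a$ it is a symmetric theta function of the Chern roots of $\GL_k$. We write it as $\vt(\hbar)^k\omega_{p,B}(y)$.

We claim that $\omega_{p,B}$ lies in the space $\Omega$ for the local parameters. At $x_B$ the virtual tangent space is that of type $A_1$ plus $E_B$, and $\GL_k$ acts trivially on $E_B$. This gives the automorphy in $y$. Next take $I$ nonzero only from the $j$-th framing line to the first coordinate line, and $J$ nonzero only from the second coordinate line to the $j$-th framing line. This point is fixed by the subtorus $y_1=a_j'-\hbar/2$, $y_2=a'_j+\hbar/2$, and has $IJ\ne0$. This gives the wheel condition.

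By the form of $\Psi$ in \eqref{eq:normal}, the two reductions at points of $B$ are obtained by dividing by $\vt(\mathfrak{gl}_k[\hbar])$ and evaluating. That is,
\begin{equation}\label{eq:two}
s_{p,\theta}|_B=\ev^+\omega_{p,B},\qquad D_p\,s_{p,\theta'}|_B=\ev^-\omega_{p,B}.
\end{equation}
By Lemma~\ref{lem:weight}(1), the second vector is the image of the first under $\ev^-\circ(\ev^+)^{-1}$. This operator does not depend on $p$. We take it as the block of $F$.

To compute $D_p$, let $B$ be the block of $p$, and $S$ the corresponding subset. By the proof of (1) and Lemma~\ref{lem:weight},
\[
\omega_{p,B}=\vt(E_B^-)\,\omega_S\Big/\prod_{j\in S}\vt(u_j),\qquad u_j=(\zeta+\hbar\sigma_j,\beta).
\]
Evaluating the second equation of \eqref{eq:two} at $p$, we find
\[
D_p=\prod_{j\in S}\frac{\vt(u_j+\hbar)}{\vt(u_j)}=(-1)^k\,\frac{\vt(N^Y_{p,\theta'})}{\vt(N^Y_{p,\theta})}.
\]
The last equality holds because crossing the wall replaces the weights $u_j$ of $N_p^Y$ by $-\hbar-u_j$, and changes no others.
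\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

\subsection{Triangular factorization}

Existence was shown in Proposition~\ref{prop:exist}. For generic $(a,z)$ consider the two matrices
\[
M^X_\theta(p,r)=\eta_\theta(p)\eta_\theta(r)\,\vt(N^Y_{p,\theta})\St^X_\theta(p,r),\qquad
M^Y_\theta(p,r)=\vt(N^Y_{p,\theta})\St^Y_\theta(r,p).
\]
We have to show that they are equal.

Put $\hgt_\theta(p)=\sum_j(\theta,\sigma_j)$. On $X_\theta$ the $\chi$-weight of $\cL_\theta$ at $p$ is $\sum_jj(\theta,\lambda_j-\mu_j)$, which is $\hgt_\theta(p)$ up to a constant. On $Y$ the $\chi$-weight of $\bigotimes\mathcal D_j$ is $-\hgt_\theta(p)$. By Lemma~\ref{lem:unique}, an off-diagonal entry $(p,r)$ of either matrix vanishes unless $\hgt_\theta(p)>\hgt_\theta(r)$. The diagonals agree. Hence
\[
U_\theta=M^X_\theta(M^Y_\theta)^{-1}
\]
is unitriangular with respect to $\hgt_\theta$.

Let $(\theta,\theta',\beta)$ be a wall crossing. Theorem~\ref{thm:X}(2) and the first part of Lemma~\ref{lem:sign} give $M^X_{\theta'}=M^X_\theta F^X$, where $F^X$ differs from $F$ by diagonal matrices on both sides. Proposition~\ref{prop:Y}(2) gives $M^Y_{\theta'}=M^Y_\theta F^Y$. Both $F^X$ and $F^Y$ are block diagonal. So they are determined by the diagonal blocks of the matrices $M$, which are invertible.

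These diagonal blocks are the same for $X$ and $Y$, in both chambers. Indeed Theorem~\ref{thm:X}(1) and Proposition~\ref{prop:Y}(1) identify them with matrices of type $A_1$ for the same local parameters, and we apply Proposition~\ref{prop:A1} and Lemma~\ref{lem:sign}. Therefore $F^X=F^Y$, and $U_{\theta'}=U_\theta$.

Every chamber is reached from the dominant one by wall crossings. So $U_\theta$ is independent of $\theta$. It is unitriangular with respect to both $\hgt_\theta$ and $\hgt_{-\theta}=-\hgt_\theta$, hence is the identity. This proves Theorem~\ref{thm:main}.

\subsection{The duality interface}

By the theorem we may define
\[
\mathfrak m(r,p)=\eta_\theta(p)\,\vt(N_p^Y)\,s^X_p(r)=\eta_\theta(r)\,\vt(N_r^X)\,s^Y_r(p).
\]
Expand $\mathfrak m$ in the product of bases of the free sheaves $\cH^X$ and $\cH^Y$. The class $s_p^X$ is a section of $\cH^X$ which is meromorphic in $z$, with poles independent of $a$ \cite{AO}. So by the first expression the coefficients are meromorphic, and their polar divisors are defined by equations in $z$ alone. By the second expression they are holomorphic in $z$ for generic $a$. Hence they have no poles. This proves Corollary~\ref{cor:interface}.

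\begin{Remark}
Exchanging $\lambda_j$ and $\lambda_{j+1}$ replaces $Y$ by another resolution $Y'$ of the slice, while on $X_\theta$ it only changes $\chi$. The two families of stable envelopes on $X_\theta$ differ by the elliptic $R$-matrix of \cite{AO}, which gives the monodromy of the quantum Knizhnik-Zamolodchikov equation. By Corollary~\ref{cor:interface} the same matrix, up to explicit diagonal factors, carries the stable envelopes of $Y$ to those of $Y'$. In this sense the commutativity of convolution on the affine Grassmannian is governed, in elliptic cohomology, by the $R$-matrix of quiver varieties.
\end{Remark}

\end{document}
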